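\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,framed,enumerate}
\usepackage[a4paper,margin=2.4cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\db}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\sol}{u^{(sol)}}

\begin{document}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger (NLS) equation on the line with initial datum in the scaling-critical space $L^1$. We prove the $L^1\to L^\infty$ dispersive estimate, for all data in the defocusing case and below the sharp threshold $\pi/2$ in the focusing case. We show that $N$-solitons are asymptotically stable under $L^1$ perturbations. For both signs the flow extends continuously to all of $L^1$ modulo a constant phase, and the Schr\"odinger map flow extends continuously to $\dot W^{1,1}$. The proofs use a $\db$-problem whose coefficient is the initial datum itself.
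\end{abstract}

\title[The cubic NLS equation in $L^1$]{Dispersion, well-posedness and stability of $N$-solitons for the cubic NLS equation in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{nls}
\ii u_t+u_{xx}+2\kappa|u|^2u=0,\qquad u(\cdot,0)=u_0,
\end{equation}
on $\R$, in the focusing case $\kappa=1$ and the defocusing case $\kappa=-1$. For $u_0\in L^2$ it has a global solution, and $u(\cdot,t)$ depends continuously on $u_0$ in $L^2$ \cite{Ts}. The linear equation obeys $\|u(\cdot,t)\|_\infty\le|4\pi t|^{-1/2}\|u_0\|_1$. The norm on the right is invariant under the scaling $u_0\mapsto\lambda u_0(\lambda\,\cdot)$ of \eqref{nls}, and it is the natural norm of scattering theory. The nonlinear decay theorems have nevertheless required stronger, weighted norms. We show that the $L^1$ norm is enough. We state the results for $t>0$; negative times follow from the symmetry $u\mapsto\overline u(x,-t)$.

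\begin{thm}\label{thm:disp}
Let $M>0$, and assume $M<\pi/2$ if $\kappa=1$. There is $C=C(M)$ such that for all $u_0\in L^1\cap L^2$ with $\|u_0\|_1\le M$,
\begin{equation*}
\|u(\cdot,t)\|_{\infty}\le C\,\|u_0\|_{1}\,t^{-1/2},\qquad t>0 .
\end{equation*}
The number $\pi/2$ cannot be increased.
\end{thm}

For $\kappa=1$ let $\G_N\subset L^1$ be the set of potentials whose scattering coefficient $a$ has exactly $N$ zeros in $\C^+$, all simple, and no real zeros (see Section \ref{sec:ist}). The union of these sets is open and dense in $L^1$ \cite{BC}. We write $\sol(x,t;z_j,c_j)$ for the $N$-soliton with poles $z_1,\dots,z_N$ and norming constants $c_1,\dots,c_N$.

\begin{thm}\label{thm:sol}
Let $\kappa=1$.
\begin{enumerate}[(a)]
\item Let $u_0\in\G_N\cap L^2$ have scattering data $(r;z_j;c_j)$. There are $C,T>0$ and numbers $c_j(t)\neq0$ such that
\begin{equation}\label{resol}
\big\|u(\cdot,t)-\sol(\cdot,t;z_j,c_j(t))\big\|_\infty\le C\,t^{-1/2},\qquad t\ge T,
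\end{equation}
and
\begin{equation}\label{Lambda}
\lim_{t\to\infty}c_j(t)=c_j\Lambda_j^2,\qquad
\log\Lambda_j=-\frac1{2\pi\ii}\int_{-\infty}^{\re z_j}\frac{\log(1+|r(s)|^2)}{s-z_j}\,ds .
\end{equation}
In particular $\|u(\cdot,t)-\sol(\cdot,t;z_j,c_j\Lambda_j^2)\|_\infty\to0$.
\item Fix an $N$-soliton with parameters $(z_j^0;c_j^0)$. There are $\epsilon_0,T,C_0>0$ with the following property. If $u_0\in L^1\cap L^2$ and
\[
\epsilon:=\|u_0-\sol(\cdot,0;z_j^0,c_j^0)\|_{1}\le\epsilon_0,
\]
then $u_0\in\G_N$, \eqref{resol} holds with $C=C_0\epsilon$, and there is a real $\alpha(t)$ such that $|z_j-z_j^0|+|c_j(t)-e^{\ii\alpha(t)}c_j^0|\le C_0\epsilon$ for all $j$ and $t\ge T$.
\end{enumerate}
\end{thm}

The $L^2$ norm does not enter the constants of Theorems \ref{thm:disp} and \ref{thm:sol}(b). In fact the equation can be solved for every integrable datum.

\begin{thm}\label{thm:wp}
Let $\kappa=\pm1$ and $u_0\in L^1$. There is a continuous function $u$ on $\R\times(0,\infty)$, unique up to a constant factor of modulus one, with the following property. Whenever $u_0^n\in L^1\cap L^2$ converges to $u_0$ in $L^1$, there are constants $\Gamma_n\in\R$ such that the corresponding solutions satisfy $e^{\ii\Gamma_n}u_n\to u$ locally uniformly. Moreover:
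\begin{enumerate}[(i)]
\item $u$ solves the equation in the sense of distributions, and $t^{1/2}\|u(\cdot,t)\|_\infty$ is bounded on every interval $(0,T]$;
\item there is a real function $\gamma$ such that $e^{\ii\gamma(t)}u(\cdot,t)\to u_0$ in $\mathcal D'(\R)$ as $t\downarrow0$;
\item the map $u_0\mapsto u$ is continuous from $L^1$ to $C(\R\times(0,\infty))/U(1)$.
\end{enumerate}
The constants $\Gamma_n$ cannot be omitted, even if $u_0\in C_c^\infty\setminus\{0\}$.
\end{thm}

The phase disappears in the geometric form of the focusing equation, the Schr\"odinger map equation
\begin{equation}\label{sm}
S_t=(S\times S_x)_x,\qquad S:\R^2\to\mathbb S^2 .
\end{equation}
This is the equation for the tangent of a vortex filament moving by the binormal flow. Let $\mathcal X$ be the space of absolutely continuous maps $S_0:\R\to\mathbb S^2$ with $S_0'\in L^1$, with the metric $\|S_0-\tilde S_0\|_\infty+\|S_0'-\tilde S_0'\|_1$.

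\begin{thm}\label{thm:sm}
The solution map of \eqref{sm}, defined on smooth data with $S_0'$ of compact support, has a unique continuous extension $\mathcal X\to C(\R^2;\mathbb S^2)$. Here the target carries the topology of locally uniform convergence. The extension solves \eqref{sm} in the sense of distributions, $\|S(\cdot,t)-S_0\|_\infty\to0$ as $t\to0$, and $\|S_x(\cdot,t)\|_\infty\le C|t|^{-1/2}$ on bounded time intervals. If $\|S_0'\|_1<\pi$, this bound holds for all $t\ne0$.
\end{thm}

Decay at the rate $t^{-1/2}$ was proved for small weighted data by Hayashi and Naumkin \cite{HN}, and for defocusing data in $H^{1,1}$ by Deift and Zhou \cite{DZ}. Asymptotic stability under perturbations with $\langle x\rangle^su_0\in L^2$, $s>1/2$, is due to Cuccagna and Pelinovsky \cite{CP} for one soliton and to Saalmann \cite{Sa} for $N$ solitons. Borghese, Jenkins and McLaughlin \cite{BJM} treated generic data in $H^{1,1}$. All these spaces are proper subspaces of $L^1$. In \cite{CP,Sa} the norming constants in \eqref{resol} can be replaced by their limits; for $L^1$ data we claim no rate in \eqref{Lambda}. Chen \cite{Ch} describes defocusing solutions with unweighted data in the $L^2$ norm.

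Local well-posedness in $L^p$, $1<p<2$, is due to Y.~Zhou \cite{YZ}. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved global well-posedness in $H^s$ for $s>-1/2$, which covers these spaces but not $L^1$. At the critical scale, Kenig, Ponce and Vega \cite{KPV} found a divergent logarithmic phase for the Dirac mass. Banica and Vega \cite{BV} solved \eqref{nls} and the binormal flow for sums of equally spaced Dirac masses; see also \cite{BLTV}. We know of no earlier result for general $L^1$ data. Uniqueness in Theorems \ref{thm:wp} and \ref{thm:sm} means uniqueness among limits of regular solutions, as in \cite{HKV}.

For the proofs we modify the solution $m$ of the Riemann--Hilbert problem twice, $m\to F\to E$. The use of non-analytic modifications goes back to McLaughlin and Miller \cite{MM} and Dieng and McLaughlin \cite{DM}. The use of entire solutions near the real axis goes back to X.~Zhou \cite{XZ}. In the $\db$-method one extends the reflection coefficient off the real line, which requires it to have some smoothness. We instead divide $m$ by the solution of the \emph{initial} problem at the point $y=x+4t\re z$. This removes the jump exactly, and the $\db$-derivative that appears is $u_0(y)$ times a unimodular factor. The logarithmic divergence is confined to a diagonal factor whose modulus stays bounded.

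Section \ref{sec:ist} collects the facts from scattering theory. The two modifications are carried out in Sections \ref{sec:jump}--\ref{sec:dbar}. The theorems are proved in Sections \ref{sec:long} and \ref{sec:wp}.

\section{The Scattering Transform and the Addition of Solitons}\label{sec:ist}

We write $z=\xi+\ii\eta$, $\sigma_3=\operatorname{diag}(1,-1)$ and $k_\eta(x)=e^{-2\eta|x|}$. Matrices carry the operator norm. For $u\in L^1$ consider
\begin{equation}\label{zs}
w_x=(-\ii z\sigma_3+U)w,\qquad U=\begin{pmatrix}0&u\\-\kappa\overline u&0\end{pmatrix}.
\end{equation}
For $\eta\ge0$ the Jost solutions $e^{-\ii zx}\mu^-$ and $e^{\ii zx}\mu^+$ are determined by
\begin{equation}\label{volt}
\begin{aligned}
\mu^-_1(x)&=1+\int_{-\infty}^xu\mu_2^-\,dy,&\quad \mu_2^-(x)&=-\kappa\int_{-\infty}^xe^{2\ii z(x-y)}\overline u\mu_1^-\,dy,\\
\mu^+_2(x)&=1+\kappa\int_x^\infty\overline u\mu_1^+\,dy,& \mu_1^+(x)&=-\int_x^\infty e^{2\ii z(y-x)}u\mu_2^+\,dy .
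\end{aligned}
\end{equation}
We set $a(z)=\det(\mu^-,\mu^+)=\mu_1^-(+\infty)=\mu_2^+(-\infty)$.

\begin{lem}\label{lem:jost}
Let $\|u\|_1\le M$ and $\eta\ge0$. The constants below depend only on $M$.
\begin{enumerate}[(i)]
\item $\mu^\pm$ and $a$ are continuous, and holomorphic for $\eta>0$. They are bounded and Lipschitz in $u\in L^1$, uniformly in $(z,x)$. We have $a\to1$ as $z\to\infty$, and
\[
|\mu_2^-|+|\mu_1^+|\le C\,k_\eta*|u|,\qquad |\mu_1^--1|+|\mu_2^+-1|\le C\|k_\eta*|u|\|_\infty .
\]
\item If $\kappa=1$, then $|a|\le|\mu^\pm|\le1$.
\item Let $\kappa=-1$, or $\kappa=1$ and $M<\pi/2$. Then $\mu_2^+$ does not vanish, and the branch of $\log\mu_2^+$ which is zero at $x=+\infty$ is bounded by $C\|u\|_1$. In particular $|a|^{\pm1}\le C$. If $\kappa=-1$, then $|\mu_1^+|<|\mu_2^+|$ and $|\mu_2^-|<|\mu_1^-|$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by iterating \eqref{volt} and from the Riemann--Lebesgue lemma. For $\kappa=1$ we have $\partial_x|\mu^-|^2=-4\eta|\mu_2^-|^2$ and $\partial_x|\mu^+|^2=4\eta|\mu_1^+|^2$. Together with $|a|\le|\mu^-||\mu^+|$ this gives (ii). The quotient $p=\mu_1^+/\mu_2^+$ satisfies
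\begin{equation}\label{ricc}
p_x=-2\ii zp+u+\kappa\overline up^2,\qquad \partial_x\log\mu_2^+=-\kappa\overline up .
\end{equation}
Hence $-|p|_x\le|u|\,\big|1+\kappa|p|^2\big|$. Integrating from $+\infty$ gives $|p|\le\tan M$ for $\kappa=1$ and $|p|\le\tanh M$ for $\kappa=-1$. The same argument applies to $\mu_2^-/\mu_1^-$, and (iii) follows.
\end{proof}

We define a matrix of determinant one by
\begin{equation}\label{sym}
m=(\mu^-/a,\ \mu^+)\quad(\eta>0),\qquad m(\overline z)=\sigma\,\overline{m(z)}\,\sigma^{-1},\qquad \sigma=\begin{pmatrix}0&1\\-\kappa&0\end{pmatrix}.
\end{equation}
Let $u$ be the solution of \eqref{nls} with Schwartz datum, and put $\theta=zx+2z^2t$. We use the following standard facts \cite{FT,DZ,Sa}. The function $a$ does not depend on $t$. The matrix $m(z;x,t)e^{-\ii\theta\sigma_3}$ solves both \eqref{zs} and
\begin{equation}\label{laxt}
w_t=\big(-2\ii z^2\sigma_3+2zU+\ii\sigma_3(U_x-U^2)\big)w .
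\end{equation}
As $z\to\infty$ we have $m=1+O(1/z)$ uniformly in $x$, and
\begin{equation}\label{rec}
u(x,t)=2\ii\lim_{z\to\ii\infty}z\,m_{12}(z;x,t).
\end{equation}
If $a$ has no real zeros, the boundary values on $\R$ satisfy
\begin{equation}\label{jump}
m_+=m_-V,\qquad V=\begin{pmatrix}1+\kappa|r|^2&\kappa\overline re^{-2\ii\theta}\\ re^{2\ii\theta}&1\end{pmatrix},\qquad 1+\kappa|r|^2=|a|^{-2},
\end{equation}
where $r$ is the reflection coefficient of $u_0$. If $\kappa=1$ and $u_0\in\G_0$, the trace formula reads
\begin{equation}\label{trace}
-\int_\R\log|a(\xi+\ii\eta)|\,d\xi=\frac\pi2\|u_0\|_2^2\qquad(\eta\ge0).
\end{equation}

For the rest of this section let $\kappa=1$. At a simple zero $z_j$ of $a$ we have $e^{-\ii z_jx}\mu^-=b_je^{\ii z_jx}\mu^+$, and the norming constant is $c_j=b_j/a'(z_j)$. Given distinct $z_1,\dots,z_N\in\C^+$ and complex lines $\lambda_1,\dots,\lambda_N\subset\C^2$, let
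\[
B=B_N\cdots B_1,\qquad B_j(z)=1+\frac{\overline z_j-z_j}{z-\overline z_j}\Pi_j,
\]
where $\Pi_j$ is the orthogonal projection onto $(B_{j-1}\cdots B_1)(z_j)\lambda_j$. Then $\ker B(z_j)=\lambda_j$ and $\det B=\mathcal B:=\prod_j(z-z_j)/(z-\overline z_j)$. The function
\[
\mathcal U(\lambda)=2\ii\lim_{z\to\infty}zB_{12}(z)
\]
is smooth in the $z_j$ and in $\lambda\in(\C\mathbb P^1)^N$. By reversing the order of the construction, one can prescribe the ranges of the $B(z_j)$ instead of the kernels, again with smooth dependence.

We recall the Darboux transformation (see \cite{CoP,KT}). Let $v$ be a Schwartz solution with data in $\G_0$ and matrix $m^v$. Given $c_j\neq0$, put
\begin{equation}\label{dress}
u=v+\mathcal U(\lambda),\qquad \lambda_j=m^v(z_j;x,t)\,\operatorname{span}\binom{1}{-c_j\mathcal B'(z_j)e^{2\ii\theta(z_j)}} .
\end{equation}
Then $u$ is a Schwartz solution. Its Jost functions are $B$ times those of $v$, its coefficient $a$ is $\mathcal B$ times that of $v$, and its norming constants are the $c_j$. The choice $v=0$ gives $\sol(x,t;z_j,c_j)$. At $t=0$ the same construction applies to $L^1$ potentials, and every $u_0\in\G_N$ arises from a unique $v_0\in\G_0$. To find $v_0$, one takes the matrix $B$ with $\operatorname{ran}B(z_j)=\operatorname{span}\mu^+(z_j;x)$ and sets $v_0=u_0-2\ii\lim zB_{12}$.

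\begin{lem}\label{lem:darb}
The map $u_0\mapsto(v_0,z_j,c_j)$ is locally Lipschitz from $\G_N$ to $L^1\times\C^{2N}$. If $u_0\in L^2$, then $v_0\in L^2$. In that case, if $v_0^n\to v_0$ in $L^1\cap L^2$, the potentials obtained from $(v_0^n,z_j,c_j)$ by \eqref{dress} converge to $u_0$ in $L^2$.
\end{lem}

\begin{proof}
The $z_j$ and $c_j$ are locally Lipschitz by Lemma \ref{lem:jost}(i). For $x\ge0$ the vectors $\mu^+(z_j;x)$ stay in a compact subset of $\C^2\setminus\{0\}$. The difference $u_0-v_0$ is a smooth function of these vectors and of the $z_j$. It vanishes when all $\mu_1^+(z_j;x)$ vanish, because $B$ is then diagonal. By \eqref{volt}, $\mu^+(z_j;\cdot)\in L^\infty$ and $\mu_1^+(z_j;\cdot)\in L^1$ are locally Lipschitz functions of $u_0$. For $x\le0$ we use $\mu^-(z_j;x)$, which spans the same line. So $u_0-v_0$ is locally Lipschitz with values in $L^1\cap L^\infty$, which proves the first two claims.

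In the last claim $\mathcal U(\lambda^n)\to\mathcal U(\lambda)$ uniformly in $x$. This sequence is also bounded in $L^1$. Indeed, for $x\ge0$ the distance from $\lambda_j^n$ to the first axis is at most $C(k_{\im z_j}*|v_0^n|+k_{\im z_j})$, and for $x\le0$ the same holds for the second axis. Convergence in $L^2$ follows by interpolation.
\end{proof}

\section{Removing the Jump}\label{sec:jump}

In Sections \ref{sec:jump}--\ref{sec:dbar} we take $u_0\in C_c^\infty$ and fix $x\in\R$ and $t>0$. We write $m(z)=m(z;x,t)$ and $m_0(z;y)=m(z;y,0)$, and $U_0$ is the matrix $U$ at time $0$. Let $\T(z;y)$ be the propagator of the compatible system \eqref{zs}, \eqref{laxt} from $(y,0)$ to $(x,t)$. It is entire in $z$ and has determinant one. Set
\[
\vartheta=zy-\theta,\qquad \Phi(z;y)=\T(z;y)e^{-\ii\vartheta\sigma_3},\qquad A^\vartheta=e^{\ii\vartheta\sigma_3}Ae^{-\ii\vartheta\sigma_3}
\]
for a matrix $A$. Since $me^{-\ii\theta\sigma_3}$ solves the system,
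\begin{equation}\label{Phi}
\Phi=m\,(m_0^\vartheta)^{-1},\qquad \partial_y\Phi=-\Phi\,U_0(y)^\vartheta .
\end{equation}
From now on, unless it appears as an independent variable, $y$ is the function
\begin{equation}\label{y}
y=y(z)=x+4t\re z .
\end{equation}
For this choice $\vartheta=2t|z|^2$ is \emph{real}, so $|A^\vartheta|=|A|$. Our first modification is $F(z)=\Phi(z;y(z))$.

\begin{lem}\label{lem:F}
$F$ is smooth on $\C$, $\det F=1$, and $F=1+O(1/z)$ as $z\to\infty$. Moreover
\[
\db F=-2t\,F\,U_0(y)^\vartheta,\qquad \db(m_0^\vartheta)=2t\,U_0(y)^\vartheta m_0^\vartheta,
\]
the second identity holding wherever $m$ is holomorphic.
\end{lem}

\begin{proof}
$\Phi$ is entire in its first argument and $\db y=2t$. So the first identity follows from \eqref{Phi}, and the second from $m_0^\vartheta=F^{-1}m$. Both $m$ and $m_0$ are $1+O(1/z)$, uniformly in the space variable.
\end{proof}

Thus $F$ has neither a jump nor poles. However, $\db F$ does not decay as $|\eta|\to\infty$. We will therefore use $F$ only in a strip $|\eta|\le h$ and return to $m$ for $|\eta|\ge2h$.

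\section{The Diagonal Factor}\label{sec:diag}

We work in one of the following three situations. Here $\K$ is a compact subset of $L^1$.
\begin{enumerate}[(A)]
\item $\|u_0\|_1\le M$, where $M<\pi/2$ if $\kappa=1$, and $h>0$ is arbitrary.
\item $u_0\in\K$ and $h\ge h_0$. The number $h_0$ is chosen so that $|m_0-1|$ and $|a-1|$ are at most $1/10$ for $\eta\ge h_0$ and all data in $\K$. This is possible because $\|k_\eta*|u_0|\|_\infty\to0$ uniformly on $\K$ as $\eta\to\infty$.
\item $\kappa=1$, $u_0\in\K\subset\G_0$ and $h\le1$.
\end{enumerate}
Constants $C$ depend only on $M$ or $\K$. The $O$-terms for $z\to\infty$ are used only qualitatively and may depend on $u_0,x,t,h$.

Let $\mu^\pm$ be the Jost functions of $u_0$. In (A) and (B) we put, for $\eta\ge h$,
\[
\ell(z;y)=-\log\mu_2^+(z;y),\qquad \omega=|u_0|+h\,k_h*|u_0|,
\]
with the branch that vanishes at $y=+\infty$. Note that $\|\omega\|_1=2\|u_0\|_1$.

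In (C) the function $\mu_2^+$ may have zeros. Here $|a|^{-1}$ and the branch of $\log a$ vanishing at infinity are bounded, uniformly on $\K$. By \eqref{volt} there is $L=L(\K)$ such that $|\mu_2^+-1|\le\frac12$ for $y\ge L$ and $|\mu_2^+/a-1|\le\frac12$ for $y\le-L$. This defines a bounded branch of $\log\mu_2^+$ for $|y|\ge L$. We take a smooth $\chi$ with $\chi=0$ on $[-L,L]$ and $\chi=1$ outside $[-2L,2L]$, and put
\[
\ell=-\chi(y)\log\mu_2^+,\qquad \omega=|u_0|+h\,k_h*|u_0|+\mathbf 1_{[-2L,2L]} .
\]
In all cases we extend $\ell$ to $\eta\le-h$ by $\ell(\overline z;y)=-\overline{\ell(z;y)}$, and we set $R=m_0e^{-\ell\sigma_3}-1$.

\begin{lem}\label{lem:ell}
For $|\eta|\ge h$ and all $y\in\R$,
\[
|\ell|+|m_0|\le C,\qquad |\partial_y\ell|\le C\omega(y),\qquad |R|\le C\omega(y)/h .
\]
Also $\ell=O(1/z)$ uniformly in $y$. In (B), and in (A) with $\kappa=-1$, the inverse of $1+sR$ is bounded by $C$ for $0\le s\le1$.
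\end{lem}

\begin{proof}
By \eqref{sym} it suffices to take $\eta\ge h$. Wherever $e^{-\ell}=\mu_2^+$ we have
\begin{equation}\label{R}
R=\begin{pmatrix}pq&p\\q&0\end{pmatrix},\qquad p=\frac{\mu_1^+}{\mu_2^+},\qquad q=\frac{\mu_2^-\mu_2^+}{a},\qquad \partial_y\ell=\kappa\overline{u}_0\,p .
\end{equation}
The bounds follow from Lemma \ref{lem:jost}. In (C) they are trivial for $|y|\le2L$, since $\omega\ge1\ge h$ there. The decay of $\ell$ follows from $m_0=1+O(1/z)$ and the choice of branches.

Finally $\det(1+sR)=1+s(1-s)pq$. In (B) we have $|pq|\le1/2$. If $\kappa=-1$, then $1+pq=(1-p\mu_2^-/\mu_1^-)^{-1}$ has positive real part by Lemma \ref{lem:jost}(iii). In both cases the determinant has real part at least $3/4$.
\end{proof}

Fix a smooth even function $\beta_1$, nondecreasing on $[0,\infty)$, with $\beta_1=0$ on $[0,1]$ and $\beta_1=1$ on $[2,\infty)$. Put $\beta=\beta_1(\eta/h)$. With $\ell(\zeta)=\ell(\zeta;y(\zeta))$ we define
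\begin{equation}\label{psi}
\psi(z)=\psi(z;x,t)=\frac{\ii}{2\pi}\iint_{\C^+}\beta'(\im\zeta)\left[\frac{\ell(\zeta)}{\zeta-z}+\frac{\overline{\ell(\zeta)}}{\overline\zeta-z}\right]dA(\zeta).
\end{equation}
Then $\db\psi=-\ell\,\db\beta$, and $\psi=O(|z|^{-1}\log|z|)$ at infinity. The function $\psi$ is not bounded in terms of $\|u_0\|_1$, but its real part is.

\begin{lem}\label{lem:psi}
The following holds with an absolute constant $C$.
\begin{enumerate}[(i)]
\item $\psi(0)\in\ii\R$, and $|\re\psi|\le C\|\ell\|_\infty$ on $\C$.
\item $|\psi(z)-\psi(0)|\le C\|\ell\|_\infty\log(2+|z|/h)$ for $|\eta|\le2h$.
\item For two points $(x,t)$, $(x',t')$ and the same $h$,
\[
|\psi(0;x,t)-\psi(0;x',t')|\le C\int_\R\sup_{\eta\ge h}|\partial_y\ell(z;y)|\left(1+\left|\log\frac{h+|y-x|/t}{h+|y-x'|/t'}\right|\right)dy .
\]
\end{enumerate}
The same bounds hold when $\ell$ and $\psi$ are replaced by their differences for two data.
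\end{lem}

\begin{proof}
From \eqref{psi} we get $\psi(\overline z)=-\overline{\psi(z)}$. Hence $\psi(0)\in\ii\R$ and $2\re\psi(z)=\psi(z)-\psi(\overline z)$. For any $z,z'$,
\[
|\psi(z)-\psi(z')|\le \frac{C\|\ell\|_\infty}h\iint_{h\le|\im\zeta|\le2h}\frac{|z-z'|}{|\zeta-z||\zeta-z'|}\,dA(\zeta).
\]
Let $z'=\overline z$ and $s=\re\zeta-\xi$. If $|\eta|\ge4h$, the integrand is at most $C|\eta|/(s^2+\eta^2)$. If $|\eta|\le4h$, it is at most $|\zeta-z|^{-1}+|\zeta-z'|^{-1}$ for $|s|\le h$ and at most $8h/s^2$ otherwise. In both cases the integral is at most $Ch$, which gives (i). For $z'=0$ and $|\eta|\le2h$ the integral is at most $Ch\log(2+|z|/h)$, which gives (ii).

For (iii) we insert $\ell(\zeta;y)=-\int_y^\infty\partial_y\ell$ into \eqref{psi} and obtain
\[
\psi(0;x,t)-\psi(0;x',t')=\frac\ii\pi\re\int_h^{2h}\beta'(\eta)\int_\R\int_{\zeta_1}^{\zeta_2}\frac{\partial_y\ell(\zeta;y)}{\zeta}\,d\zeta\,dy\,d\eta ,
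\]
where $\zeta_1=(y-x)/4t+\ii\eta$ and $\zeta_2=(y-x')/4t'+\ii\eta$. The integrand is holomorphic in $\zeta$. If $\re\zeta_1$ and $\re\zeta_2$ have the same sign we integrate along the segment. Otherwise we first follow the circle $|\zeta|=|\zeta_1|$ to $-\overline\zeta_1$ and then the segment. On either path $\int|d\zeta|/|\zeta|\le C(1+|\log|\zeta_1/\zeta_2||)$. The last assertion holds because $\psi$ is real-linear in $\ell$.
\end{proof}

\section{The $\db$-Problem}\label{sec:dbar}

Our second modification is
\begin{equation}\label{E}
E=F\,(1+\beta R^\vartheta)\,e^{g\sigma_3},\qquad g=\beta\ell+\psi .
\end{equation}
By Lemmas \ref{lem:ell} and \ref{lem:psi}, $|e^{\pm g}|\le C$. From now on we assume $\tau^{-1}\le th^2\le\tau$ for some $\tau\ge1$, and constants may depend on $\tau$.

\begin{lem}\label{lem:E}
$E$ solves the following problem.
\begin{framed}
\noindent\textbf{$\db$-problem for $E$:}
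\begin{enumerate}[(i)]
\item $E$ is continuous on $\C$, and $E\to1$ as $z\to\infty$.
\item $E=m\,e^{\psi\sigma_3}$ for $|\eta|\ge2h$.
\item $\db E=F\,X\,e^{g\sigma_3}$, where
\begin{equation}\label{X}
X=-2t(1-\beta)U_0(y)^\vartheta+(\db\beta)R^\vartheta-2t\beta(1-\beta)(\partial_y\ell)R^\vartheta\sigma_3 .
\end{equation}
\end{enumerate}
\end{framed}
\noindent Moreover $|X|\le Ct\,\omega(y)\mathbf 1_{|\eta|\le2h}$.
\end{lem}

\begin{proof}
Properties (i) and (ii) follow from \eqref{Phi} and the decay of $F-1$, $R$, $\ell$ and $\psi$. We have $\db\ell=2t\partial_y\ell$ and hence $\db g=2t\beta\partial_y\ell$. By Lemma \ref{lem:F},
\[
\db(R^\vartheta)=2t\,U_0^\vartheta(1+R^\vartheta)-2t(\partial_y\ell)(1+R^\vartheta)\sigma_3 .
\]
Differentiating \eqref{E} now gives (iii). The bound on $X$ follows from Lemma \ref{lem:ell}, $|\db\beta|\le C/h$ and $h^{-2}\le\tau t$.
\end{proof}

When $1+\beta R^\vartheta$ has a bounded inverse, we can write
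\begin{equation}\label{W}
\db E=EW,\qquad W=e^{-g\sigma_3}(1+\beta R^\vartheta)^{-1}Xe^{g\sigma_3},\qquad |W|\le Ct\,\omega(y)\mathbf 1_{|\eta|\le2h}.
\end{equation}
We introduce the notation
\[
\mathcal Cf(z)=\frac1\pi\iint\frac{f(\zeta)}{z-\zeta}\,dA(\zeta),\qquad
[f]_\xi^2=\frac1h\int_{-2h}^{2h}|f(\xi+\ii\eta)|^2d\eta,\qquad \|f\|_*=\sup_\xi\,[f]_\xi .
\]
Convolution in $\eta$ with $(s+\ii\eta)^{-1}$ has norm at most $\min(2\pi,4h/|s|)$ on $L^2(-2h,2h)$. So for $f$ supported in the strip $|\eta|\le2h$,
\begin{equation}\label{cauchy}
[\mathcal Cf]_\xi\le C\int_\R\frac{[f]_{\xi'}}{1+|\xi-\xi'|/h}\,d\xi' .
\end{equation}

\begin{lem}\label{lem:apriori}
In each of the situations (A), (B), (C) we have $\|F\|_*\le C$. If $\kappa=1$, then even $|F|\le C$ on $\C$.
\end{lem}

\begin{proof}
\emph{The case $\kappa=1$.} Lemma \ref{lem:jost}(ii) holds at every time, and $a$ is conserved. Hence $|F|\le|m||m_0|\le C|a|^{-2}$ in $\C^+$. This settles (A) and (C), and (B) for $\eta\ge h_0$; the lower half plane follows by symmetry.

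In (B) it remains to treat $0\le\eta\le h_0$. Fix $\xi_0$, put $y_0=x+4t\xi_0$, and consider $e^{-t(z-\xi_0)^2}\T(z;y_0)$. It tends to zero at both ends of this strip, because the Hermitian parts of the matrices in \eqref{zs} and \eqref{laxt} are $O(1+|\xi|)$ there. On $\R$ the matrix $\T$ is unitary. On $\eta=h_0$, \eqref{Phi} gives $|\T|\le Ce^{4th_0|\xi-\xi_0|}$. The maximum principle yields
\[
|F(\xi_0+\ii\eta)|=|\T(\xi_0+\ii\eta;y_0)|\le Ce^{5th_0^2}\le Ce^{5\tau}.
\]

\emph{The case $\kappa=-1$.} Now (B) is a special case of (A). Write $m=E\mathcal M$, so that
\[
\mathcal M=e^{-g\sigma_3}(1+\beta R^\vartheta)^{-1}m_0^\vartheta .
\]
Then $|\mathcal M|\le C$, $\db\mathcal M=-W\mathcal M$ off $\R$, and $\mathcal M$ has the jump \eqref{jump}. Let $f=\mathcal C[W\mathcal M]$. By \eqref{W} and \eqref{cauchy}, $\|f\|_*\le C$. For real $s$,
\[
|f(s)|\le C\int t\,\omega(x+4t\xi)\,\varphi\Big(\frac{s-\xi}h\Big)d\xi,\qquad \varphi(s)=\int_{-2}^2\frac{d\eta}{|s-\ii\eta|}\in L^2(\R),
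\]
so $\|f\|_{L^2(\R)}\le Ch^{1/2}$. The function $n=m-\mathcal M-f$ is holomorphic off $\R$, bounded, and $O(|z|^{-1}\log|z|)$ at infinity. It therefore belongs to the Hardy spaces $H^2(\C^\pm)$, and $n_+=n_-V+f(V-1)$. By Cauchy's theorem $\int_\R n_+n_-^*=0$. The Hermitian part of $V$ is $\operatorname{diag}(|a|^{-2},1)\ge C^{-1}$. Taking the real part of the trace, we find
\[
\|n_\pm\|_{L^2(\R)}\le C\|f\|_{L^2(\R)}\le Ch^{1/2}.
\]
The $L^2$ norm of an $H^2$ function on a vertical half-line is controlled by its norm on $\R$ (the Fej\'er--Riesz inequality). Hence $\|n\|_*\le C$. It follows that $\|m\|_*\le C$, and so $\|F\|_*\le C$.
\end{proof}

\begin{prop}\label{prop:main}
In each of the situations (A), (B), (C),
\begin{equation}\label{formula}
E=1+\mathcal C[\db E],\qquad u(x,t)=\frac{2\ii}\pi\iint(\db E)_{12}\,dA ,
\end{equation}
and
\begin{equation}\label{bounds}
|u(x,t)|\le Ch\|\omega\|_1,\qquad |E(z)-1|\le Ch\int_\R\frac{\omega(y')\,dy'}{|z-(y'-x)/4t|}\quad\text{for }|\eta|\ge3h .
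\end{equation}
\end{prop}

\begin{proof}
$\db E$ is bounded and integrable, so the first identity follows from Liouville's theorem. Multiply its $12$-entry by $z$ and let $z\to\ii\infty$. Lemma \ref{lem:E}(ii) and \eqref{rec} then give the second identity. By Lemmas \ref{lem:E} and \ref{lem:apriori}, $\int|\db E|\,d\eta\le Cth\,\omega(x+4t\xi)$. Integration in $\xi$ gives \eqref{bounds}.
\end{proof}

\section{Proof of Theorems \ref{thm:disp} and \ref{thm:sol}}\label{sec:long}

In this section $h=t^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{thm:disp}]
For $u_0\in C_c^\infty$ the estimate is \eqref{bounds} in situation (A). In general we approximate $u_0$ in $L^2$ by $C_c^\infty$ functions of no larger $L^1$ norm, and use the continuity of the flow in $L^2$.

For sharpness let $\kappa=1$, and take $0\le u_0\in C_c^\infty$ with $\pi/2<\|u_0\|_1<\pi$ (compare \cite{KS}). Then $a$ is real on the imaginary axis, $a(0)=\cos\|u_0\|_1<0$, and $a(\ii\infty)=1$. So \eqref{zs} has an eigenvalue $\ii\eta_1$ with $\eta_1>0$ at all times. The corresponding operator differs from a self-adjoint one by an operator of norm $\|u(\cdot,t)\|_\infty$. Hence $\|u(\cdot,t)\|_\infty\ge\eta_1$ for all $t$.
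\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
In case (b), $a$ is uniformly $C\epsilon$-close to the Blaschke product of the soliton, so $u_0\in\G_N$ by Rouch\'e's theorem. Let $v_0\in\G_0\cap L^2$ be given by Lemma \ref{lem:darb}. In case (b) that lemma gives
\begin{equation}\label{close}
\|v_0\|_1+|z_j-z_j^0|+|c_j-c_j^0|\le C\epsilon .
\end{equation}
Choose $v_0^n\in C_c^\infty\cap\G_0$ converging to $v_0$ in $L^1\cap L^2$, with $\|v_0^n\|_1\le\|v_0\|_1$. Let $v_n$ be the corresponding solutions, and let $u_n$ be given by \eqref{dress}. Then $u_n(\cdot,t)\to u(\cdot,t)$ in $L^2$ for each $t$.

We apply Sections \ref{sec:jump}--\ref{sec:dbar} to $v_n$. In case (a) we use situation (C) with $\K=\{v_0,v_0^1,v_0^2,\dots\}$, and we set $\epsilon=1$. In case (b) we use situation (A) with $M=1$. In both cases $\|\omega\|_1+\|\ell\|_\infty\le C\epsilon$. All estimates are uniform in $n$, and we drop this index. Choose $T\ge1$ so that $3h\le\min_j\im z_j$ for $t\ge T$.

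\emph{Step 1: the residual term.} By \eqref{bounds}, $|v(x,t)|+|E(z_j)-1|\le C\epsilon t^{-1/2}$. Since $m^v(z_j)=E(z_j)e^{-\psi(z_j)\sigma_3}$, the line $\lambda_j$ in \eqref{dress} lies within $C\epsilon t^{-1/2}$ of the line spanned by $(1,-w_j)^T$, where
\[
w_j=c_je^{2\psi(z_j;x,t)}\mathcal B'(z_j)e^{2\ii\theta(z_j)} .
\]
Let $x_j=-4t\re z_j$. Because $\re\psi$ is bounded, $|w_j|$ is comparable to $e^{-2\im z_j(x-x_j)}$. From \eqref{psi} and $|\partial_y\ell|\le C\omega$ we get
\begin{equation}\label{slow}
|\psi(z_j;x,t)-\psi(z_j;x',t)|\le C\epsilon\,|x-x'|/t .
\end{equation}
If we replace $\psi(z_j;x,t)$ by $\psi(z_j;x_j,t)$ in $w_j$, the line therefore moves by at most
\[
C\epsilon\,t^{-1}|x-x_j|\,e^{-2\im z_j|x-x_j|}\le C\epsilon/t .
\]
The function $\mathcal U$ is Lipschitz on the compact manifold $(\C\mathbb P^1)^N$. So \eqref{resol} holds with constant $C\epsilon$ and
\[
c_j(t)=c_j\,e^{2\psi(z_j;x_j,t)} .
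\]
Next, \eqref{psi} gives $|\psi(z_j;x,t)-\psi(z_1;x,t)|\le C\|\ell\|_\infty$. Together with \eqref{slow} and Lemma \ref{lem:psi}(i), this shows that
\[
2\psi(z_j;x_j,t)=\ii\alpha(t)+O(\epsilon),\qquad \alpha(t)=2\im\psi(z_1;x_1,t).
\]
With \eqref{close} this gives the last estimate in (b).

\emph{Step 2: the limit of $c_j(t)$.} Take $x=x_j$, so that $y=4t(\xi-\re z_j)$. By \eqref{psi},
\[
\psi(z_j;x_j,t)=\frac\ii\pi\int_h^{2h}\beta'(\eta)\int_\R\frac{\re\ell(\xi+\ii\eta)}{\xi-z_j}\,d\xi\,d\eta+O(h).
\]
Let $a^v$ be the coefficient of $v$. As $t\to\infty$, the bounded function $\re\ell$ tends to $0$ for $\xi>\re z_j$. For $\xi<\re z_j$ it tends to $-\log|a^v(\xi)|=\frac12\log(1+|r(\xi)|^2)$. The convergence is uniform in $n$, by compactness in $L^1$.

It remains to control large $|\xi|$. There, Lemma \ref{lem:jost}(ii) and \eqref{R} give
\[
|\re\ell|\le-\log|a^v(\xi+\ii\eta)|+C\omega(y)/h .
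\]
By \eqref{trace}, the integral of the right-hand side in $\xi$ is bounded uniformly in $n$ and $t\ge1$. So the region $|\xi|>\rho$ contributes $O(1/\rho)$. Hence $\psi(z_j;x_j,t)\to\log\Lambda_j$, uniformly in $n$.

\emph{Step 3: the limit $n\to\infty$.} The numbers $\Lambda_j$ of $u_n$ converge to those of $u$. Indeed, the functions $\log|a^{v_n}|$ converge uniformly and are bounded in $L^1(\R)$. For fixed $t$, the numbers $c_j(t)$ and $e^{\ii\alpha(t)}$ stay in a compact subset of $\C\setminus\{0\}$, and we pass to a subsequence along which they converge. All the estimates persist in the limit. The last assertion of (a) follows because, as in Step 1, $\sol$ is a Lipschitz function of the $\log c_j$, uniformly in $(x,t)$.
\end{proof}

\section{Proof of Theorems \ref{thm:wp} and \ref{thm:sm}}\label{sec:wp}

Let $u_0^n\in C_c^\infty$ converge to $u_0$ in $L^1$. We use situation (B) with $\K=\{u_0,u_0^1,u_0^2,\dots\}$. Then \eqref{W} holds, and $\|E\|_*+\|E^{-1}\|_*\le C$. We remove the divergent constant by setting
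\[
\widehat E=e^{\psi(0)\sigma_3}Ee^{-\psi(0)\sigma_3}.
\]
Then $\db\widehat E=\widehat E\widehat W$, where $\widehat W$ is given by \eqref{W} with $g$ replaced by $g-\psi(0)$.

\begin{lem}\label{lem:conv}
Take $h=h_0$. Then $e^{2\psi_n(0;0,1)}u_n$ converges locally uniformly on $\R\times(0,\infty)$. If $\kappa=1$, then also $\|\widehat E_n-\widehat E_k\|_*\to0$ as $n,k\to\infty$, locally uniformly in $(x,t)$.
\end{lem}

\begin{proof}
Let $(x,t)$ range over a compact set, and put $d=\|u_0^n-u_0^k\|_1$. Let $\omega_{nk}$ be the function $\omega$ formed with $u_0^n-u_0^k$. By \eqref{volt}, \eqref{R} and Lemma \ref{lem:jost}(i), for $|\eta|\ge h$,
\[
|\ell_n-\ell_k|\le Cd,\qquad |R_n-R_k|\le Cd,\qquad |R_n-R_k|+|\partial_y(\ell_n-\ell_k)|\le C(\omega_{nk}+d\,\omega_k).
\]
With \eqref{X} and Lemma \ref{lem:psi}(i),(ii) we obtain
\[
|\widehat W_n-\widehat W_k|\le C\omega_{nk}(y)+C\omega_k(y)\min\big(1,\ d\log(2+|\xi|/h)\big).
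\]
The functions $\omega_k$ converge in $L^1$. Hence
\[
D_{nk}:=\int\sup_\eta|\widehat W_n-\widehat W_k|\,d\xi\to0
\]
uniformly on the compact set. The matrix $\widehat E_n\widehat E_k^{-1}$ tends to $1$ at infinity, so
\begin{equation}\label{diff}
\widehat E_n\widehat E_k^{-1}=1+\mathcal C\big[\widehat E_n(\widehat W_n-\widehat W_k)\widehat E_k^{-1}\big].
\end{equation}
Multiply the $12$-entry by $2\ii z$ and let $z\to\ii\infty$. The Cauchy--Schwarz inequality in $\eta$ gives
\[
\big|e^{2\psi_n(0;x,t)}u_n(x,t)-e^{2\psi_k(0;x,t)}u_k(x,t)\big|\le CD_{nk}.
\]
Now apply Lemma \ref{lem:psi}(iii) to $\ell_n-\ell_k$, with $(x',t')=(0,1)$. The logarithm there is bounded uniformly in $y$. So $\psi_n(0;x,t)-\psi_n(0;0,1)$ is a uniform Cauchy sequence, and the first claim follows. For $\kappa=1$ the matrices $\widehat E^{\pm1}$ are bounded, and the second claim follows from \eqref{diff} and \eqref{cauchy}.
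\end{proof}

For small times we take $h=t^{-1/2}\ge h_0$ and put
\[
\Omega(x)=\int\frac{\omega(y)\,dy}{1+h|y-x|},\qquad \delta(t)=\sup_n\|\Omega_n\|_\infty .
\]
The functions $\omega$ are bounded in $L^1$ and equi-integrable, uniformly in $n$ and $h$. Hence $\delta(t)\to0$ as $t\downarrow0$. Young's inequality gives $\|\Omega\|_{3/2}^{3/2}\le C/h$, and so
\begin{equation}\label{L2}
h\|\Omega\|_2^2\le C\delta^{1/2}.
\end{equation}
By Lemma \ref{lem:jost}(i), \eqref{R}, \eqref{cauchy} and Proposition \ref{prop:main},
\begin{equation}\label{small}
|\ell|+|R|+\|E-1\|_*\le C\delta,\qquad |E(3\ii h)-1|+|E(4\ii h)-1|\le C\Omega(x).
\end{equation}

\begin{lem}\label{lem:init}
There are real numbers $\gamma_n(t)$ such that for every $\phi\in C_c^\infty$,
\[
\lim_{t\downarrow0}\ \sup_n\left|\int\phi\,\big(e^{\ii\gamma_n(t)}u_n(\cdot,t)-u_0^n\big)\,dx\right|=0 .
\]
\end{lem}

\begin{proof}
We drop the index $n$; all $o(1)$-terms are uniform in $n$.

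\emph{Step 1: a better kernel.} Let $z=\ii\eta$ with $\eta\in\{3h,4h\}$. Then $p=m_{12}/m_{22}=E_{12}/E_{22}$ satisfies \eqref{ricc} at time $t$. Therefore
\[
\int\phi u=-2\eta\int\phi p-\int\phi'p-\kappa\int\phi\,\overline up^2 .
\]
By \eqref{small} and \eqref{bounds} we have $|p|\le C\Omega$, $|p-E_{12}|\le C\Omega^2$ and $|u|\le Ch$. So \eqref{L2} gives
\[
\int\phi u=-2\eta\int\phi\,E_{12}(\ii\eta)\,dx+o(1).
\]
We divide by $\eta$, subtract the identities for the two values of $\eta$, and use \eqref{formula}. The result is
\[
\int\phi u=\frac{2\ii}\pi\int\phi(x)\iint K(z/h)\,(EW)_{12}\,dA\,dx+o(1),\qquad K(z)=\frac{-12}{(3\ii-z)(4\ii-z)} .
\]
On the support of $W$ we have $|K(z/h)|\le C(1+h|y-x|)^{-2}$.

\emph{Step 2: linearization.} Put
\[
X^{\rm lin}=e^{4\ii t|z|^2}\Big(-2t(1-\beta)u_0(y)+(\db\beta)\int_{\pm\infty}^ye^{2\ii z(y'-y)}u_0(y')\,dy'\Big),\qquad\pm\eta>0 .
\]
By \eqref{volt}, \eqref{X}, \eqref{W}, \eqref{small} and Lemma \ref{lem:psi},
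\[
\big[(EW)_{12}-e^{-2\psi(0)}X^{\rm lin}\big]_\xi\le C\delta\,t\,\omega(y)\log(2+h|y-x|).
\]
After multiplication by $K$ and integration in $z$ and $x$, this error contributes $O(\delta)$. By scaling, $\frac{2\ii}\pi\iint K(z/h)X^{\rm lin}dA$ is the convolution of $u_0$ with $h\varrho(h\,\cdot)$, for a fixed function $\varrho\in L^1$. It converges in $L^1$ to $cu_0$ with $c=\int\varrho$, uniformly on $\K$. Thus
\[
\int\phi u=c\int\phi(x)\,e^{-2\psi(0;x,t)}u_0(x)\,dx+o(1).
\]

\emph{Step 3: the phase is nearly constant.} We have $|\partial_y\ell|\le C\delta|u_0(y)|$. So Lemma \ref{lem:psi}(iii) gives
\[
|\psi(0;x,t)-\psi(0;x',t)|\le C\delta\int|u_0(y)|\Big(1+\Big|\log\frac{|y-x|}{|y-x'|}\Big|\Big)dy .
\]
The integral of the bracket over $(x,x')\in\operatorname{supp}\phi\times[0,1]$ is bounded uniformly in $y$. Let $\overline\psi(t)\in\ii\R$ be the mean of $\psi(0;x',t)$ over $x'\in[0,1]$. Then $\psi(0;\cdot,t)-\overline\psi(t)\to0$ in $L^1(\operatorname{supp}\phi)$. Since $\K$ is equi-integrable,
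\[
\int\phi u=c\,e^{-2\overline\psi(t)}\int\phi u_0+o(1).
\]
The constant $c$ does not depend on the datum. For a fixed nonzero datum in $C_c^\infty$ we have $u(\cdot,t)\to u_0$, and therefore $|c|=1$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Let $u$ be the limit in Lemma \ref{lem:conv}. Interlacing two sequences shows that, up to a constant phase, $u$ does not depend on the sequence in $C_c^\infty$. A diagonal argument then gives (iii). If $u_0\in L^1\cap L^2$, we can approximate in both norms, so $u$ is the $L^2$ solution up to a constant phase. Hence the convergence statement holds for all sequences in $L^1\cap L^2$.

A locally uniform limit of solutions is a distributional solution. The bound in (i) is \eqref{bounds} with $h=\max(h_0,t^{-1/2})$. For (ii) we fix $t$ and let $n\to\infty$ in Lemma \ref{lem:init}, along a subsequence for which $e^{\ii\gamma_n(t)-\ii\Gamma_n}$ converges.

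It remains to show that the phases are needed. Let $u_0\in C_c^\infty\setminus\{0\}$ and $\alpha>0$. Take $0\le\phi\in C_c^\infty$ with $\int\phi=1$, and a point $y_*$ to the right of the support of $u_0$. Put
\[
u_0^n=u_0+\epsilon_n\lambda_n\phi(\lambda_n(\cdot-y_*)),\qquad \epsilon_n\to0,\qquad\epsilon_n^2\log\lambda_n=\pi\alpha .
\]
Let $(x,t)=(0,1)$. For large positive $\xi$ we have $\ell_n=0$, and for large negative $\xi$ we have $\ell_n=-\log a_n$. Evaluating $a_n=\det(\mu^-,\mu^+)$ between the two supports gives
\[
\log a_n(z)=\log a(z)+\log a^{\epsilon_n\phi}(z/\lambda_n)+O(\epsilon_n/|z|),
\]
where $a^{\epsilon\phi}$ is the coefficient of $\epsilon\phi$. By \eqref{volt}, $\log a^{\epsilon\phi}(z)$ equals $-\kappa\epsilon^2/2+O(\epsilon^4+\epsilon^2|z|)$ for $|z|\le1$ and is $O(\epsilon^2/|z|)$ for $|z|\ge1$. Inserting this in \eqref{psi}, we find $\psi_n(0)\to\psi(0)-\ii\kappa\alpha/2$. By Lemma \ref{lem:conv}, $u_n\to e^{\ii\kappa\alpha}u$, where $u$ is the smooth solution with datum $u_0$.
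\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sm}]
Let $\kappa=1$. We use the gauge equivalence of \cite{Ha,ZT}. Put $\Sigma=-\sum_kS_k\sigma_k$ with the Pauli matrices $\sigma_k$, so that \eqref{sm} reads $\Sigma_t=\ii(\Sigma\Sigma_x)_x$. Given $S_0\in\mathcal X$, solve $G_0'=\frac12G_0\Sigma_0\Sigma_0'$ in $SU(2)$ with $G_0(0)\Sigma_0(0)G_0(0)^{-1}=\sigma_3$. Then $\Sigma_0=G_0^{-1}\sigma_3G_0$ and $G_0'=U_0G_0$, with a potential satisfying $|u_0|=|S_0'|/2$. Approximating $u_0$ shows that smooth maps with $S_0'$ of compact support are dense in $\mathcal X$. If such maps $S_0^n$ converge to $S_0$ in $\mathcal X$, we can arrange that $G_0^n\to G_0$ uniformly and $u_0^n\to u_0$ in $L^1$.

For smooth data the solution is $\Sigma=G^{-1}\sigma_3G$, where $G$ solves \eqref{zs}, \eqref{laxt} at $z=0$ with $G(\cdot,0)=G_0$. It satisfies $|S_x|=2|u|$. Since
\[
G(x,t)=F(0)G_0(x)=e^{-\psi(0)\sigma_3}\widehat E(0)G_0(x),
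\]
the divergent phase cancels, and for every admissible $h$,
\begin{equation}\label{Sigma}
\Sigma(x,t)=G_0(x)^{-1}\widehat E(0)^{-1}\sigma_3\widehat E(0)\,G_0(x).
\end{equation}
We have to pass from the norm $\|\cdot\|_*$ to the value at $z=0$. In the disc $|z|<h$ we have $\beta=0$, and therefore
\[
\widehat E=HJ,\qquad H(z)=e^{\psi(0)\sigma_3}\Phi(z;x),\qquad J(z)=\Phi(z;x)^{-1}\Phi(z;y(z))\,e^{(\psi(z)-\psi(0))\sigma_3}.
\]
Here $H$ is holomorphic and $J(0)=1$. So $\widehat E(0)$ is the mean of $\widehat EJ^{-1}$ over the disc. The matrix $\Phi(z;x)^{-1}\Phi(z;y(z))$ is obtained by integrating the differential equation in \eqref{Phi} from $x$ to $y(z)$, and $|\im\vartheta|\le4th^2$ on this interval. By Lemma \ref{lem:psi}(ii), $J^{\pm1}$ is bounded and is a Lipschitz function of $u_0\in L^1$, uniformly in the disc.

Take first $h=h_0$. Lemma \ref{lem:conv} shows that $\widehat E_n(0)$ converges locally uniformly for $t>0$. By \eqref{Sigma}, so does $S_n$. For small $t$ take $h=t^{-1/2}$. Then $J=1+O(\delta)$ in the disc, and \eqref{small} gives $\widehat E(0)=1+O(\delta)$. Hence
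\[
\sup_n\|S_n(\cdot,t)-S_0^n\|_\infty\le C\delta(t)\to0 .
\]
Negative times follow from the symmetry $S\mapsto-S(x,-t)$. Thus $S_n$ converges locally uniformly on $\R^2$ for every approximating sequence, which gives the continuous extension and the convergence to $S_0$. The bounds on $S_x$ follow from \eqref{bounds} and Theorem \ref{thm:disp}. Since $|t|^{-1/2}$ is locally integrable, they also allow us to pass to the limit in \eqref{sm}.
\end{proof}

\end{document}
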